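\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,amscd}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{main}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ct}{\mathbf L}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Levine--Morel Cobordism\\ in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

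\begin{document}
\maketitle

\begin{abstract}
We prove that the algebraic cobordism of Levine and Morel agrees with Annala's derived algebraic cobordism on smooth quasi-projective varieties over any field, with integer coefficients. Together with a theorem announced by Buchanan, this identifies Levine--Morel cobordism with $\MGL^{2*,*}$ over every perfect field. Instead of resolving the singularities of a quasi-smooth derived scheme, we embed it as a divisor in a less singular one.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a field and $X$ a smooth quasi-projective $k$-scheme. Levine and Morel \cite{LM} defined the algebraic cobordism $\Omega_*(X)$ by generators and relations which involve only smooth varieties and line bundles. The definition makes sense over any field. But the construction of general pullbacks, the universal property, and Levine's comparison \cite{L} with Voevodsky's $\MGL$ rely on resolution of singularities, and were obtained in characteristic zero.

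Following Lowrey and Sch\"urg \cite{LS}, one can get pullbacks for free by admitting quasi-smooth derived schemes in both the generators and the relations. This leads to the universal precobordism $p\Omega$ of Annala and Yokura \cite{AY} and to its quotient $d\Omega$, the derived algebraic cobordism of Annala \cite{A1,A2}. There are natural maps
\begin{equation}\label{maps}
\Omega_*(X)\xrightarrow{\ \iota\ }p\Omega_*(X)\longrightarrow d\Omega_*(X).
\end{equation}
In characteristic zero the composite is an isomorphism \cite{LS,A1}. Over a perfect field of characteristic $p$, Annala \cite{A3} showed by means of alterations that it is surjective after inverting $p$. In this paper we prove that it is bijective, with no prime inverted and no hypothesis on $k$.

The inverse is built as follows. To a quasi-smooth derived scheme $Z$ we attach a number $\mu(Z)$, the dimension of its projectivized obstruction sheaf, which is negative exactly when $Z$ is smooth. Suppose that $k$ is infinite and that $Z$ is singular and projective over $X$. We show that $Z$ is a virtual Cartier divisor in a quasi-smooth $H$, again projective over $X$, with $\mu(H)<\mu(Z)$, and that any finite set of line bundles can be made to extend from $Z$ to $H$. Iterating, we get a chain of divisors
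$$Z=Z_0\subset Z_1\subset\cdots\subset Z_n$$
with $Z_n$ smooth. If $T_i$ is an extension of $\cO_{Z_i}(Z_{i-1})$ to $Z_n$, we send
\begin{equation}\label{inverse}
[Z]\longmapsto [Z_n;T_1,\dots,T_n]\in\Omega_*(X).
\end{equation}
The heart of the matter is that this class does not depend on the chain.

\begin{main}\label{main}
Let $k$ be any field and $X$ a smooth quasi-projective $k$-scheme.
\begin{enumerate}
\item The map $\iota:\Omega_*(X)\to p\Omega_*(X)$ is an isomorphism.
\item The map $p\Omega_*(X)\to d\Omega_*(X)$ is an isomorphism.
\item Grade $\Omega$ by codimension, and give it the products and pullbacks which result from part 1. For every oriented cohomology theory $A^*$ on smooth quasi-projective $k$-schemes, in the sense of \cite[Definition 1.1.2]{LM}, there is a unique natural ring homomorphism $\Omega^*\to A^*$ commuting with projective pushforwards.
\end{enumerate}
\end{main}

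On the motivic side, Bachmann and Hopkins \cite{BH} have recently proved the Hopkins--Morel theorem at the characteristic. Buchanan \cite[Theorem 3]{B} has since announced that the natural map $d\Omega^*(X)\to\MGL^{2*,*}(X)$ is an isomorphism for $X$ smooth and quasi-projective over a perfect field. His account is part of a workshop report, and we use it only for the next statement. Since $\MGL^{2*,*}$ is an oriented cohomology theory, that statement is immediate from Main Theorem \ref{main}.

\begin{cor}\label{mgl}
Let $k$ be perfect, and grant \cite[Theorem 3]{B}. Then
$$\Omega^*(X)\xrightarrow{\ \cong\ }\MGL^{2*,*}(X)$$
for every smooth quasi-projective $X$, and $\Omega^*$ is the universal oriented cohomology theory on such schemes.
\end{cor}

Section \ref{back} fixes the definitions and Section \ref{obs} introduces $\mu$. The scheme $H$ is constructed in Sections \ref{zero} and \ref{thick} (Theorem \ref{tthick}), and the independence of \eqref{inverse} is proved in Section \ref{virt} (Theorem \ref{text}). The three parts of the main theorem are deduced in Section \ref{comp}.

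The use of general residual intersections to improve a cycle goes back to Hironaka \cite{H}. The idea of blowing up the ambient space until a subvariety becomes a connected component of the zero locus of a section is due to Koll\'ar and Voisin \cite{KV}, who did this for smooth subvarieties. We need a version for singular and derived subschemes in which the subscheme itself is not changed, and we obtain it by a different construction.

\section{Some background}\label{back}

All the groups in \eqref{maps} are additive in $X$, so we take $X$ connected. We fix an ample line bundle $\cO_X(1)$. Pullbacks of bundles are usually left out of the notation.

Our derived schemes have finitely many nonzero homotopy sheaves, all coherent, and their truncations are separated and of finite type over $k$. Fibre products and zero loci $Z(\sigma)$ are derived. A point is a $\bar k$-point, dimensions are those of truncations, and $\dim\emptyset=-\infty$. Thus a set of negative dimension is empty.

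A derived scheme $Y$ is \emph{projective over $X$} if it has a closed immersion over $X$ into some $X\times\bP^N$. It suffices that $Y$ be proper over $X$ and carry a line bundle which is $X$-ample on the truncation, because Serre vanishing for the homotopy sheaves allows one to lift sections. Such a $Y$ has an ample line bundle $\cO(1)$ with sections $x_0,\dots,x_q$ whose nonvanishing loci $Y_{x_j}$ form an affine cover. For any section $x$ of a line bundle $G$ and any quasi-coherent complex $\mathcal F$,
\begin{equation}\label{loc}
\pi_i\Gamma(Y_x,\mathcal F)=\operatorname*{colim}_n\ \pi_i\Gamma(Y,\mathcal F\otimes G^n).
\end{equation}
In particular every vector bundle has a globally generated twist, and every line bundle is a ratio of two globally generated ones. This gives the following lemma.

\begin{lem}\label{embed}
Let $Z$ be projective over $X$, and let finitely many line bundles on $Z$ be given. There is a closed immersion over $X$ of $Z$ into a product $P=X\times\bP^{N_1}\times\cdots\times\bP^{N_t}$, of arbitrarily large dimension, such that all of them extend to $P$, and the globally generated ones have globally generated extensions. \qed
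\end{lem}

An \emph{$X$-cycle} is a quasi-smooth derived $k$-scheme of pure virtual dimension which is projective over $X$. A \emph{divisor} is a virtual Cartier divisor, that is, the zero locus of a section of a line bundle. We write $L_\bullet$ for a finite unordered list of line bundles. Let $\bL$ be the Lazard ring and $F(u,v)=\sum a_{ij}u^iv^j$ the universal formal group law.

The group $\Omega_*(X)$ \cite[Chapter 2]{LM} is the $\bL$-module generated by isomorphism classes $[Z;L_\bullet]$, where $Z$ is a smooth $X$-cycle. These symbols are additive for disjoint unions, and are subject to three relations.
\begin{itemize}
\item[(Dim)] $[Z;L_\bullet]=0$ if there is a smooth morphism from $Z$ to a smooth quasi-projective $W$ such that more than $\dim W$ members of the list come from $W$.
\item[(Sect)] $[Z;\cO(D),L_\bullet]=[D;L_\bullet]$ for a smooth divisor $D\subset Z$.
\item[(FGL)] $[Z;M\otimes M',L_\bullet]=\sum a_{ij}[Z;M^{(i)},M'^{(j)},L_\bullet]$, where $M^{(i)}$ stands for $i$ copies of $M$.
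\end{itemize}
Over any field, the classes $[Z]$ with empty list generate $\Omega_*(X)$ as an abelian group \cite[Lemma 2.5.11]{LM}.

For the derived theories we follow \cite[Section 2.3]{A3}. The group $p\Omega_*(X)$ is generated by the classes $[Z]$ of all $X$-cycles, additive for disjoint unions, subject to the \emph{double point relations}
\begin{equation}\label{dp}
[W_0]=[D_1]+[D_2]-[\bP_{D_1\cap D_2}(\cO(D_1)\oplus\cO)].
\end{equation}
Here $W$ is an $X$-cycle with a map to $\bP^1$, the fibre over $0$ is $W_0$, and the fibre over $\infty$ is the sum of the divisors $D_1$ and $D_2$. The further relation which defines $d\Omega_*(X)$ is recalled in Section \ref{comp}. Derived fibre product gives both theories products and pullbacks. The first Chern class of a line bundle is the class of the zero locus of any section. These classes are nilpotent and obey a formal group law (\cite[Theorem 6.25]{AY}, \cite[Theorem 3.15]{A2}). Hence $p\Omega_*(X)$ is an $\bL$-module with elements $[Z;L_\bullet]$, and (Sect) and (FGL) hold for all $X$-cycles and all divisors.

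Relation (Dim) holds there too. By pullback from $W$ it is enough to see that $[Z;L_1,\dots,L_r]=0$ if $r>\dim Z$. By \eqref{loc}, $L_1$ is a ratio of two line bundles with sections which vanish at no generic point of $Z$. Now (FGL) and (Sect) reduce the claim to their zero loci, and induction on $\dim Z$ applies. This defines $\iota$.

We use the following facts from \cite{KR}. A closed immersion $i:Z\to Y$ is quasi-smooth of codimension $c$ if and only if the shifted cotangent complex $C_{Z/Y}=\ct_{Z/Y}[-1]$ is a vector bundle of rank $c$. In that case $Z$ is locally the zero locus of $c$ functions. The blow-up $\Bl_ZY\to Y$ is projective and quasi-smooth, is an isomorphism over $Y-Z$, and commutes with all base changes. Its exceptional divisor $E$ is the bundle of rank one quotients of $C_{Z/Y}$, and $\cO(-E)$ is relatively ample.

Let $I_{Z/Y}$ be the fibre of $\cO_Y\to i_*\cO_Z$. The universal derivation gives a map
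$$d:I_{Z/Y}\to i_*C_{Z/Y},$$
natural in the pair $Z\subset Y$. It takes local equations to a basis, so its fibre is connective.

Finally we need Milnor patching \cite[Chapter 16]{SAG}. Pushouts of derived schemes along pairs of closed immersions exist, and a connective module or algebra on such a pushout is the same as one on each piece, with an identification over the common subscheme. In particular line bundles can be glued.

From here to the end of Section \ref{virt} the field $k$ is infinite, so that dense open subsets of affine spaces have rational points.

\section{The obstruction scheme}\label{obs}

Let $Z$ be quasi-smooth over $k$. For a point $z$ put
$$K_z(Z)=H_1(\ct_{Z/k}\otimes k(z)).$$
This is the dual of the fibre at $z$ of the coherent sheaf $\mathcal H^1(\ct_{Z/k}^\vee)$. Hence the pairs $(z,[\lambda])$ with $0\ne\lambda\in K_z(Z)$ are the points of a scheme $\Sigma(Z)$, projective over the truncation of $Z$. We set
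$$\mu(Z)=\dim\Sigma(Z).$$
Then $\mu(Z)<0$ if and only if $Z$ is smooth. The spaces $K_z$ are unchanged by smooth pullback. If $Z\subset P$ is a quasi-smooth closed immersion and $P$ is quasi-smooth, the transitivity triangle gives an exact sequence, natural in the pair,
\begin{equation}\label{seq}
0\to K_z(P)\to K_z(Z)\xrightarrow{\ \kappa\ }C_{Z/P}\otimes k(z)\to\mathfrak m_z/\mathfrak m_z^2 .
\end{equation}
The last term is the Zariski cotangent space of the truncation of $P$. If $Z=Z(\sigma)$, the last map is the transpose of the derivative of $\sigma$.

A finite-dimensional space $W$ of sections of a vector bundle $V$ \emph{generates jets} on an open set $U$ if $W\otimes\bar k\to V\otimes\pi_0\cO_z/\mathfrak m_z^2$ is onto at every point of $U$. This property passes to closed subschemes. On an affine scheme such a $W$ exists: multiply module generators by $1$ and by algebra generators.

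\begin{lem}\label{bertini}
Let $P$ be quasi-smooth, $V$ a vector bundle of rank $r$ with a section $\sigma_0$, and $W$ a space of sections generating jets on $U$. Let $T\to U$ be of finite type. For general $w\in W$, the zero locus $Z$ of $\sigma_0+w$ in $U$ satisfies
$$\dim(T\times_UZ)\le\dim T-r,\qquad \mu(Z)\le\mu(P)-r .$$
\end{lem}

\begin{proof}
Each point of $T$ imposes $r$ independent conditions on $w$, which gives the first bound. The locus in $U$ where $\dim\mathfrak m_z/\mathfrak m_z^2=n$ has dimension at most $n$. Given $z$ in this locus and a line in $V_z^\vee$, it takes $r+n$ independent conditions for the section to vanish at $z$ and for the line to kill its derivative. The pairs of a point and a line form a family of dimension at most $n+r-1$. So for general $w$ the last map of \eqref{seq} is injective at every point of $Z$, and $\Sigma(Z)=\Sigma(P)|_Z$. Apply the first bound to $\Sigma(P)|_U$.
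\end{proof}

Our ambient spaces will become singular, and the next definition says how much of this we can allow.

\begin{defn}
Let $s\ge0$. A quasi-smooth closed immersion $Z\subset P$ of codimension $c\ge1$, with $P$ quasi-smooth, is \emph{$s$-admissible} if
$$\mu(Z)\le s,\qquad \dim\Sigma(P)|_Z\le s-1,\qquad \mu(P)\le s+c-2 .$$
\end{defn}

For smooth $P$ this only says that $\mu(Z)\le s$.

We shall twice use the following construction. Let $Z\subset Y$ be a quasi-smooth closed immersion of codimension $c$ and $g$ a section of a line bundle $G$ on $Y$. Put
\begin{equation}\label{blow}
D=Z\cap Z(g),\qquad \pi:B=\Bl_DY\to Y,
\end{equation}
and let $e$ be the canonical section of $\cO(E)$. As $D$ is a divisor on $Z$, the universal property of the blow-up lifts $Z\to Y$ to a map $Z\to B$, with $Z\times_BE=D$. Locally, choose equations $f_1,\dots,f_c$ for $Z$ and trivialize $G$. The whole construction is then pulled back along $(g,f):Y\to\bA^{1+c}$ from the \emph{linear model}, in which $Z$ is the first axis and $D$ is the origin. So $B$ has homogeneous coordinates $\gamma,\varphi_1,\dots,\varphi_c$ with
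\begin{equation}\label{model}
g=e\gamma,\qquad f_i=e\varphi_i,\qquad Z=Z(\varphi_1,\dots,\varphi_c).
\end{equation}
In particular $Z\subset B$ is again a quasi-smooth closed immersion of codimension $c$.

\begin{lem}\label{adm}
Let $Z\subset P$ be $s$-admissible.
\begin{enumerate}
\item For a map from $Z$ to a smooth connected variety $S$, the graph $Z\subset P\times S$ is $s$-admissible.
\item If $g$ is general in a space of sections generating jets on $P$, then $Z\subset B=\Bl_DP$ is $s$-admissible.
\end{enumerate}
\end{lem}

\begin{proof}
In part 1 both $\mu(P)$ and $c$ increase by $\dim S$, and $\Sigma(P)|_Z$ does not change.

In part 2, Lemma \ref{bertini} applied on $Z$ gives $\mu(D)\le s-1$ and $\dim\Sigma(P)|_D\le s-2$. Nothing changes outside $E$. Let $y\in E$ lie over $z\in D$. Since $E\to D$ is a $\bP^c$-bundle, $K_y(E)=K_z(D)$. Comparing \eqref{seq} for $D\subset P$ and for $E\subset B$, we find
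$$K_y(B)=\{\lambda\in K_z(D):\ \kappa(\lambda)\text{ vanishes in the quotient $y$ of }C_{D/P}\otimes k(z)\}.$$
If $\kappa(\lambda)\ne0$, this confines $y$ to a hyperplane, and such pairs $(y,[\lambda])$ have dimension at most $(s-1)+(c-1)$. If $\kappa(\lambda)=0$, then $\lambda\in K_z(P)$, and such pairs have dimension at most $(s-2)+c$. Thus $\mu(B)\le s+c-2$. Finally $Z$ meets $E$ in a section over $D$, above which $\Sigma(B)$ has dimension at most $\mu(D)\le s-1$.
\end{proof}

\section{Zero loci}\label{zero}

We must treat several cycles at once, so we work relative to a base which may be singular.

\begin{defn}
An \emph{$s$-configuration} consists of a derived scheme $Y$ projective over $X$, a quasi-smooth closed immersion $\cZ\subset Y$ of constant codimension, and finitely many closed immersions $P_i\subset Y$ of $X$-cycles, such that each
$$Z_i=\cZ\times_YP_i\subset P_i$$
is $s$-admissible. A \emph{modification} is a projective quasi-smooth map $Y'\to Y$ with a lift of $\cZ$, such that $\cZ\subset Y'$ and the $Y'\times_YP_i$ again form an $s$-configuration. A line bundle on $Y$ is \emph{polarizing} if it is globally generated and its restriction to $\cZ$ is $X$-ample.
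\end{defn}

A modification leaves $\cZ$ and the $Z_i$ unchanged, and polarizing bundles pull back to polarizing bundles. This section is devoted to the following result.

\begin{thm}\label{tzero}
Every $s$-configuration has a modification $B\to Y$ carrying a vector bundle $V$, a section $\sigma$ of $V$, and a line bundle $\Theta$, with the following properties.
\begin{enumerate}
\item The rank of $V$ is the codimension of $\cZ$ in $B$, and $Z(\sigma)=\cZ\sqcup\cZ'$ with $\mu(\cZ'\times_YP_i)\le s-2$ for all $i$.
\item $\Theta$ is trivial on $\cZ$. For every polarizing $\cL$ on $Y$, the bundle $\cL\otimes\Theta$ is globally generated and $X$-ample on $B$.
\end{enumerate}
\end{thm}

The proof requires dividing by $e$, which may be a zero divisor. The next lemma provides the divisions we need.

\begin{lem}\label{divide}
In the situation of \eqref{blow}, write $I=I_{Z/Y}$, $J=I_{Z/B}$, $C=C_{Z/Y}$ and $C'=C_{Z/B}$.
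\begin{enumerate}
\item The natural maps $\pi^*I\to J$ and $C\to C'$ are $e$ times maps
$$\delta:\pi^*I\to J(-E),\qquad \bar\delta:C\to C'(-D)$$
which commute with $d$. Locally $\delta(f_i)=\varphi_i$, and $\bar\delta$ is an isomorphism.
\item For a vector bundle $U$ on $Y$, the following square of spectra is cartesian:
$$\begin{CD}
\Gamma(B,J\otimes U(-2E)) @>e>> \Gamma(B,J\otimes U(-E))\\
@VdVV @VVdV\\
\Gamma(Z,C'\otimes U(-2D)) @>g>> \Gamma(Z,C'\otimes U(-D)).
\end{CD}$$
\end{enumerate}
\end{lem}

\begin{proof}
Since $Z\times_BE=D$, we have $J|_E=I_{D/E}$ and $C'|_D=C_{D/E}$. The map of pairs $(D\subset E)\to(Z\subset Y)$ factors through the pair $(D\subset D)$, whose ideal and conormal bundle are zero. This gives nullhomotopies of $\pi^*I\to J|_E$ and $C\to C'|_D$, compatible with $d$, and hence the maps $\delta$ and $\bar\delta$. Their formation commutes with base change, so the remaining assertions of part 1 can be read off from the linear model \eqref{model}.

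In part 2, the map between the cofibres of the rows is
$$d:\Gamma(E,I_{D/E}\otimes\cO_E(1)\otimes U)\to\Gamma(D,C_{D/E}\otimes\cO_E(1)\otimes U),$$
where $\cO_E(1)=\cO(-E)|_E$. Here $D$ is a section of the projective bundle $E\to D$, and $U|_E$ comes from $D$. The direct image of $I_{D/E}\otimes\cO_E(1)$ on $D$ is the bundle of linear forms vanishing on that section, and $d$ maps it isomorphically to $C_{D/E}\otimes\cO_E(1)$. So the cofibres agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tzero}]
We begin with a way of choosing $g$. Let $\epsilon\in\pi_{-1}\Gamma(Y,\mathcal F)$, with $\mathcal F$ connective. This class vanishes on affine opens, so by \eqref{loc} there is an $n$ with $x_j^n\epsilon=0$ for all $j$. Again by \eqref{loc}, for all large $m$ the space $\sum_jx_j^n\,\pi_0\Gamma(Y,\cO(m-n))$ contains a finite-dimensional subspace generating jets on $Y$. A general member $g$ of this subspace satisfies $g\epsilon=0$, and by Lemma \ref{adm} the blow-up \eqref{blow} for $\cZ$ and $g$ is a modification. We call it a \emph{blow-up killing $\epsilon$}, and write $G=\cO(m)$. Note that $G|_\cZ=\cO(D)$.

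\medskip\noindent\emph{Step 1: extending the conormal bundle.}
Let $C=C_{\cZ/Y}$. Generators of a twist of $C$ define a map $\psi:\cZ\to\Gr$ to a Grassmannian. Then $C$ is the restriction, along the graph, of a vector bundle $\widetilde C$ on $Y\times\Gr$. The conormal bundle of the graph is an extension of $\psi^*\ct_\Gr$ by $C$, whose class is the composite
$$\epsilon:\psi^*\ct_\Gr\to\ct_\cZ\to\ct_{\cZ/Y}=C[1].$$
Let $Y'\to Y$ be a blow-up killing $\epsilon$. By Lemma \ref{divide}(1), $C_{\cZ/Y'}\cong C\otimes G$, and under this isomorphism $C\to C_{\cZ/Y'}$ is multiplication by $g$. The extension class for the graph in $Y'\times\Gr$ is therefore $g\epsilon=0$. So the conormal bundle of $\cZ$ in $Y'\times\Gr$ is the restriction of $(\widetilde C\otimes G)\oplus\ct_\Gr$.

By Lemma \ref{adm}, $Y'\times\Gr$ is a modification. Replacing $Y$ by it, we may assume that there is a vector bundle $V_0$ on $Y$ with an isomorphism $\nu:V_0^\vee|_\cZ\to C$. We regard $\nu$ as a section of $C\otimes V_0$.

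\medskip\noindent\emph{Step 2: a section cutting out $\cZ$.}
The obstruction to lifting $\nu$ along $d$ to a section of $I\otimes V_0$ is a class $\epsilon'\in\pi_{-1}\Gamma(Y,\operatorname{fib}(d)\otimes V_0)$. Let $B\to Y$ be a blow-up killing $\epsilon'$; the letters $g,G,D,E$ now refer to it. Then there is a section $\sigma_1$ of $I\otimes V_0\otimes G$ with $d\sigma_1=g\nu$. We get
$$d\,\delta(\sigma_1)=g\,\bar\delta(\nu),$$
where $\bar\delta(\nu)$ is a section of $C'\otimes V_0(-D)=C'\otimes V_0\otimes G(-2D)$. Lemma \ref{divide}(2), with $U=V_0\otimes G$, yields a section $\sigma_0$ of $J\otimes V_0\otimes G(-2E)$ with $d\sigma_0=\bar\delta(\nu)$. Thus $d\sigma_0$ is an isomorphism.

\medskip\noindent\emph{Step 3: the bundle $\Theta$.}
Put $\Theta=G(-E)$. It has the section $\theta=g/e$, locally equal to $\gamma$, which trivializes it on $\cZ$. By \eqref{loc}, if $m$ was taken large enough in Step 2, there are finitely many sections $b_\alpha$ of $I\otimes G$ which generate $\pi_0$ of this sheaf, each a multiple of some $x_j$. Put $\theta_\alpha=\delta(b_\alpha)$. These are sections of $J\otimes\Theta$. As sections of $\Theta$, their common zero set is $\cZ$, by \eqref{model}. Each $B_{\theta_\alpha}$ is affine, since it is the nonvanishing locus of a section of a relatively ample bundle over some $Y_{x_j}$.

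Let $\cL$ be polarizing. Generators of $\cL$, together with $\theta$ and the $\theta_\alpha$, define a proper map $B\to X\times\bP^N\times\bP^{N'}$. Each fibre lies either in an affine $B_{\theta_\alpha}$, or in $\cZ$, which is finite over $X\times\bP^N$. So the map is finite. This proves property 2.

\medskip\noindent\emph{Step 4: the residual scheme.}
Put $V=V_0\otimes G(-2E)\otimes\Theta^n$. The affine opens $B_{\theta_\alpha}$ cover $B-\cZ$. By \eqref{loc}, for large $n$ there is a finite-dimensional space $W$ of sections of $V$, spanned by multiples of the $\theta_\alpha^2$, which generates jets on $B-\cZ$. Its members lift to sections of $J\otimes V$ whose differentials vanish at every point of $\cZ$. Let
$$\sigma=\theta^n\sigma_0+w$$
with $w\in W$ general. As $\sigma$ lifts to $J\otimes V$, we have a closed immersion $\cZ\to Z(\sigma)$. Its cotangent complex vanishes because $d\sigma$ is an isomorphism. So it is \'etale, and $Z(\sigma)=\cZ\sqcup\cZ'$. If $c$ is the rank of $V$, then $\mu(B\times_YP_i)\le s+c-2$, and Lemma \ref{bertini} gives $\mu(\cZ'\times_YP_i)\le s-2$.
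\end{proof}

\section{Thickenings}\label{thick}

We can now lower $\mu$. The control in parts 2 and 3 below is what will allow us to compare different choices.

\begin{thm}\label{tthick}
Let $(\cZ\subset Y;P_i)$ be an $s$-configuration and $\cL$ a polarizing bundle. There is a projective quasi-smooth map $\cH\to Y$, and an embedding over $Y$ of $\cZ$ as a divisor in $\cH$, such that:
\begin{enumerate}
\item each $H_i=\cH\times_YP_i$ is an $X$-cycle with $\mu(H_i)\le s-1$;
\item the normal bundle of $\cZ$ in $\cH$ is $(\cL\otimes\cO_X(1))^{-n}|_\cZ$ for some $n$;
\item for every polarizing $\cL'$ and all large $j$, the bundle $\cL'^{\,j}|_\cZ$ extends to an $X$-ample line bundle on $\cH$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $B,V,\sigma,\Theta$ from Theorem \ref{tzero}, and let $c$ be the rank of $V$. A subscript $i$ denotes base change to $P_i$. The bundle $A=\cL\otimes\Theta\otimes\cO_X(1)$ is ample on $B$. Choose $n$ so that $V\otimes A^n$ and $V\otimes A^{2n}$ have spaces of sections generating jets, and let $(\tau_1,\tau_2)$ be a general pair from these spaces.

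Let $Q\to B$ be the $\bP^1$-bundle whose homogeneous coordinates $t_0$ and $t_1$ are sections of $\cO_Q(1)$ and $\cO_Q(1)\otimes A^{-n}$. Define
$$\cH=Z(t_0^2\sigma+t_0t_1\tau_1+t_1^2\tau_2)\subset Q .$$
The divisor $t_1=0$ on $\cH$ is $S=Z(\sigma)=\cZ\sqcup\cZ'$, and $t_0$ trivializes $\cO_Q(1)$ on it. Hence $\cZ$ is a divisor in $\cH$ with normal bundle $A^{-n}|_\cZ$, which proves part 2. For part 3 use $\cO_Q(1)\otimes(\cL'\otimes\Theta)^j$.

It remains to bound $\mu(H_i)$. On the open set $t_1\ne0$ put $u=t_0/t_1$. The sections $u\tau_1+\tau_2$ generate jets there. Since $\mu(Q_i)\le s+c-1$, Lemma \ref{bertini} gives the bound $s-1$ on this open set.

Now consider the points $y\in S_i$. Admissibility along $Z_i$ and Theorem \ref{tzero}(1) give
$$\mu(S_i)\le s,\qquad \dim\Sigma(B_i)|_{S_i}\le s-1 .$$
We have $K_y(H_i)\subset K_y(S_i)$. The derivative at $y$ of the equation of $H_i$ in the direction of $t_1$ is $\tau_1(y)$. So \eqref{seq}, for $H_i\subset Q_i$ and for $S_i\subset B_i$, shows that every $\lambda\in K_y(H_i)$ satisfies
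\begin{equation}\label{cond}
\langle\kappa(\lambda),\tau_1(y)\rangle=0,
\end{equation}
where $\kappa:K_y(S_i)\to V_y^\vee$. The points of $\Sigma(S_i)$ with $\kappa(\lambda)=0$ form $\Sigma(B_i)|_{S_i}$. At every other point, \eqref{cond} is a nontrivial linear condition on $\tau_1$, so for general $\tau_1$ it holds on a set of dimension at most $s-1$. This proves part 1.
\end{proof}

Two kinds of configuration will be needed. In both, $Y$ is a classical scheme and the $P_i$ are smooth.

\begin{lem}\label{pair}
Let $D$ be a divisor in an $X$-cycle $Z$, with $\mu(D),\mu(Z)\le s$, and let $L_\bullet$ be line bundles on $Z$. There is an $s$-configuration with $\cZ=Z$, $P_1=Y$ smooth, and $P_0\subset P_1$ a smooth divisor, such that $Z_0=D$ and the $L_\bullet$ extend to $Y$.
\end{lem}

\begin{proof}
Embed $Z$ in $P$ by Lemma \ref{embed}, so that the $L_\bullet$ extend and $\cO(D)$ extends to a bundle $\cM$. Let $Y=\bP(\cM\oplus\cO)$ be the projective completion of $\cM$, and $P_0$ its zero section. Lift $Z\to P$ to $Y$ by the canonical section of $\cO(D)$. A map from a quasi-smooth scheme to a smooth one is quasi-smooth, so this is the required configuration.
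\end{proof}

Suppose that an $X$-cycle $Z$ is embedded over $X$ as a divisor in two $X$-cycles $H$ and $H'$. We call $H$ and $H'$ \emph{adjacent} if the normal bundle of $Z$ in each of them extends to a line bundle on the other, and if they carry $X$-ample line bundles with isomorphic restrictions to $Z$.

\begin{lem}\label{glue}
Let $H$ and $H'$ be adjacent, with $\mu(Z),\mu(H),\mu(H')\le s$. Let $L_\bullet$ and $L'_\bullet$ be lists of line bundles on $H$ and $H'$ with isomorphic restrictions to $Z$. There is an $s$-configuration with smooth $P_0,P_1,P_2$, in which $P_0$ is a divisor in both $P_1$ and $P_2$, such that
$$(Z_1\supset Z_0\subset Z_2)\ \cong\ (H\supset Z\subset H'),$$
and such that $L_\bullet$ and $L'_\bullet$ are restrictions of one list on $Y$.
\end{lem}

\begin{proof}
Let $\cZ$ be the pushout of $H$ and $H'$ along $Z$. It is proper over $X$, and the two $X$-ample bundles glue to an $X$-ample bundle, so $\cZ$ is projective over $X$. Glue $\cO_H(Z)$ to an extension to $H'$ of its restriction to $Z$, obtaining a line bundle $\cM$ on $\cZ$. In the same way $\cO_{H'}(Z)$ gives $\cM'$. Glue also $L_\bullet$ to $L'_\bullet$. By Lemma \ref{embed}, embed $\cZ$ in a smooth $P$ of large dimension to which all these bundles extend.

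Inside $\bP(\cM\oplus\cM'\oplus\cO)$ put
$$P_1=\bP(\cM\oplus\cO),\qquad P_2=\bP(\cM'\oplus\cO),\qquad P_0=\bP(\cO)=P,\qquad Y=P_1\cup P_2 .$$
Then $Y$ is the pushout of $P_1$ and $P_2$ along $P_0$. The canonical sections of $\cO_H(Z)$ and $\cO_{H'}(Z)$ give closed immersions $H\to P_1$ and $H'\to P_2$. Both pull back over $P_0$ to the given embedding $Z\to P$. They induce a closed immersion $\cZ\to Y$, and by Milnor patching its base changes to $P_1,P_0,P_2$ are $H,Z,H'$.

The almost perfect complex $\ct_{\cZ/Y}[-1]$ restricts on $H$ and on $H'$ to vector bundles of one and the same rank. So it is a vector bundle, and $\cZ\subset Y$ is quasi-smooth of constant codimension.
\end{proof}

\section{Virtual classes}\label{virt}

We now show that \eqref{inverse} is well defined.

\begin{thm}\label{text}
There is a unique way to assign an element $\langle Z;L_\bullet\rangle\in\Omega_*(X)$ to each isomorphism class of $X$-cycles with a list of line bundles, so that $\langle Z;L_\bullet\rangle=[Z;L_\bullet]$ for smooth $Z$, and
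\begin{equation}\label{sect}
\langle Z;\cO(D),L_\bullet\rangle=\langle D;L_\bullet\rangle
\end{equation}
for every divisor $D\subset Z$. These elements are additive for disjoint unions, vanish for sufficiently long lists drawn from a fixed finite set of bundles, and satisfy {\rm(FGL)}.
\end{thm}

The proof is by induction. Fix $s\ge0$, and suppose that the elements have been defined for $\mu\le s-1$, with all the stated properties as long as only such cycles are involved. For $s=0$ this is the definition of $\Omega_*(X)$.

Let $\mu(Z)\le s$. A \emph{thickening} of $(Z;L_\bullet)$ is an $X$-cycle $H$ with $\mu(H)\le s-1$, containing $Z$ as a divisor over $X$, together with extensions $\widetilde L_\bullet$ of the $L_\bullet$. Thickenings exist: embed $Z$ in $P$ by Lemma \ref{embed} and apply Theorem \ref{tthick} with $Y=P_1=P$. The \emph{value} of a thickening is
$$v(H)=\langle H;\cO(Z),\widetilde L_\bullet\rangle .$$

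\begin{lem}\label{adj}
Adjacent thickenings have the same value.
\end{lem}

\begin{proof}
Let $H$ and $H'$ be adjacent. Apply Theorem \ref{tthick} to the configuration of Lemma \ref{glue}. Write $T=\cO_\cH(\cZ)$, and let $\widetilde L_\bullet$ denote the common list on $Y$. The cycle $H_1=\cH\times_YP_1$ contains two divisors: $H$, whose line bundle is $T$, and $H_0=\cH\times_YP_0$, whose line bundle restricts to $\cO_H(Z)$ on $H$. All three cycles have $\mu\le s-1$. Using \eqref{sect} twice,
$$v(H)=\langle H_1;T,\cO(H_0),\widetilde L_\bullet\rangle=\langle H_0;T,\widetilde L_\bullet\rangle .$$
The same computation in $H_2$ gives the same answer for $v(H')$.
\end{proof}

\begin{lem}\label{chain}
Any two thickenings $H$ and $H'$ of $(Z;L_\bullet)$ are joined by a chain $H,R,R',H'$ of thickenings in which neighbours are adjacent.
\end{lem}

\begin{proof}
Let $M$ and $M'$ be the normal bundles of $Z$ in $H$ and $H'$. Choose globally generated $X$-ample line bundles $A$ on $H$ and $A'$ on $H'$. By Lemma \ref{embed}, embed $Z$ in a smooth $P$ so that $M$, $M'$ and the $L_\bullet$ extend, and so that $A|_Z$ and $A'|_Z$ extend to globally generated bundles $\cL$ and $\cL'$. These two bundles are polarizing. Let $R$ and $R'$ be given by Theorem \ref{tthick} for $Z\subset P$, using $\cL$ and $\cL'$ respectively. We equip them with the extensions of $L_\bullet$ coming from $P$.

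The normal bundle of $Z$ in $R$ is a power of $(A\otimes\cO_X(1))|_Z$, so it extends to $H$. The bundle $M$ extends to $P$, hence to $R$. A large power of $A|_Z$ has $X$-ample extensions to both. So $H$ and $R$ are adjacent, and likewise $H'$ and $R'$.

The normal bundles of $Z$ in $R$ and $R'$ both come from $P$, and by Theorem \ref{tthick}(3) a large power of $\cL|_Z$ has $X$-ample extensions to both $R$ and $R'$. So these two are adjacent as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{text}]
For $\mu(Z)\le s$ we define $\langle Z;L_\bullet\rangle$ to be the value of a thickening. This is forced by \eqref{sect}, which proves uniqueness. It is well defined by Lemmas \ref{adj} and \ref{chain}. If $\mu(Z)\le s-1$, it agrees with the previous definition, by \eqref{sect} at that stage.

Let $D\subset Z$ be a divisor, with $\mu(D),\mu(Z)\le s$. Apply Theorem \ref{tthick} to the configuration of Lemma \ref{pair}, and put $T=\cO_\cH(\cZ)$. Then $H_1$ is a thickening of $Z$, its divisor $H_0$ is a thickening of $D$, and $\cO(H_0)$ extends $\cO(D)$. Hence
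$$\langle Z;\cO(D),L_\bullet\rangle=\langle H_1;T,\cO(H_0),\widetilde L_\bullet\rangle=\langle H_0;T,\widetilde L_\bullet\rangle=\langle D;L_\bullet\rangle .$$

Additivity follows by taking disjoint unions of thickenings. Given finitely many line bundles on $Z$, a single $H$ serves for all lists made from them and their tensor products. So the vanishing for long lists and (FGL) are inherited from $H$. This completes the induction.
\end{proof}

\section{Comparison with derived cobordism}\label{comp}

\begin{proof}[Proof of Main Theorem \ref{main}, part 1]
Assume first that $k$ is infinite. In $p\Omega_*(X)$ we have $[Z;L_\bullet]=[H;\cO(Z),\widetilde L_\bullet]$ for any thickening $H$. Induction on $\mu$ shows that $\iota$ is onto.

Next we check that the elements $\langle Z\rangle$ satisfy \eqref{dp}, by the computation which Levine and Pandharipande \cite{LP} made for smooth varieties. For an $X$-cycle $S$ with a line bundle $N$, put
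$$\beta(S,N)=\sum_{i,j\ge1}a_{ij}\,\langle S;N^{(i-1)},(N^{-1})^{(j-1)}\rangle .$$
This is unchanged when $N$ is replaced by $N^{-1}$. In the situation of \eqref{dp} we have $\cO(W_0)\cong\cO(D_1)\otimes\cO(D_2)$, and this bundle is trivial on $D_1\cap D_2$. So \eqref{sect} and (FGL) give
\begin{equation}\label{beta}
\langle W_0\rangle=\langle D_1\rangle+\langle D_2\rangle+\beta(D_1\cap D_2,\cO(D_1)).
\end{equation}
Let $Q=\bP_S(N\oplus\cO)$, with $S$ as its zero section, and apply \eqref{beta} to the blow-up of $Q\times\bP^1$ along $S\times\infty$. There $W_0$, $D_1$ and $D_2$ are all isomorphic to $Q$ over $X$, and $D_1\cap D_2=S$. Hence $\beta(S,N)=-\langle Q\rangle$, and \eqref{beta} becomes \eqref{dp}.

Thus $[Z]\mapsto\langle Z\rangle$ defines a homomorphism $p\Omega_*(X)\to\Omega_*(X)$. Its composite with $\iota$ fixes the classes of smooth cycles, and these generate $\Omega_*(X)$. So $\iota$ is injective.

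For finite $k$ we use the transfer argument of \cite{LM}. An extension $k'/k$ of degree $n$ is the residue field of a smooth divisor of degree $n$ on $\bP^1$. So in both theories
$$[Z_{k'};L_\bullet]=[Z\times\bP^1;\cO(n),L_\bullet]=n\,[Z;L_\bullet].$$
That is, extension of scalars followed by pushforward is multiplication by $n$. For a prime $\ell$, the union of the extensions of $\ell$-power degree is an infinite field. All generators and relations are of finite presentation, so they descend from this field to a finite stage. Hence the kernel and cokernel of $\iota$ are $\ell$-primary torsion groups. Since $\ell$ is arbitrary, they vanish.
\end{proof}

We now recall the \emph{decomposition relation}, which defines $d\Omega_*(X)$ as a quotient of $p\Omega_*(X)$ \cite[Section 2.3]{A3}. Let $\Delta\subset\bA^2$ be the curve $x_1x_2=0$, let $\Delta_i$ be the line $x_i=0$, and let $\Delta_{12}$ be the origin. Let $Z$ be an $X$-cycle with a map to the stack $[\Delta/\bG_m^2]$. Write $Z_1,Z_2,Z_{12}$ for the pullbacks of $\Delta_1,\Delta_2,\Delta_{12}$, and $L_1,L_2$ for the two tautological line bundles. If $Z_1$ and $Z_2$ are quasi-smooth, the relation is
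\begin{equation}\label{dec}
[Z]-[Z_1]-[Z_2]=\sum_{i,j\ge1}a_{ij}\,[Z_{12};L_1^{(i-1)},L_2^{(j-1)}].
\end{equation}

\begin{proof}[Proof of Main Theorem \ref{main}, part 2]
We show that \eqref{dec} already holds in $p\Omega_*(X)$.

First, $Z\to[\Delta/\bG_m^2]$ is quasi-smooth. Locally we may lift the map to $\Delta$, and only points $z$ over the origin need attention. Take fibres of cotangent complexes at $z$. Since $Z_1$ is quasi-smooth, the boundary map
$$H_2(\ct_{\Delta_1/\Delta})=H_2(\ct_{Z_1/Z})\to H_1(\ct_Z)$$
is injective. It factors through $H_2(\ct_{\Delta_1/\Delta})\to H_1(\ct_\Delta)$, which is an isomorphism because $\Delta_1$ is smooth. So $H_1(\ct_\Delta)\to H_1(\ct_Z)$ is injective, and $H_2(\ct_{Z/\Delta})=0$, as claimed.

Blow up $\bA^2\times\bP^1$ at $(0,\infty)$, and let $\widetilde\Delta$ be the strict transform of $\Delta\times\bP^1$. It is a $\bG_m^2$-invariant hypersurface in a smooth threefold. Its fibre over $0$ is $\Delta$. Its fibre over $\infty$ is the sum of two Cartier divisors, namely $\Delta_1\sqcup\Delta_2$ and the conic $x_1x_2=0$ in the exceptional plane, and these meet in two points. Put
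$$W=Z\times_{[\Delta/\bG_m^2]}[\widetilde\Delta/\bG_m^2].$$
By the previous paragraph $W$ is an $X$-cycle. Let $Z'$ be the divisor $x_1x_2=0$ in the bundle $\bP(L_1\oplus L_2\oplus\cO)$ over $Z_{12}$. The double point relation for $W$ reads
$$[Z]-[Z_1]-[Z_2]=[Z']-[\bP_{Z_{12}}(L_1\oplus\cO)]-[\bP_{Z_{12}}(L_2\oplus\cO)].$$
So the left side of \eqref{dec}, like the right side, depends only on $Z_{12}\to X$ and the restrictions of $L_1,L_2$ to $Z_{12}$. The cycle $Z'$, with its evident map to $[\Delta/\bG_m^2]$, gives the same data. For $Z'$ the relation \eqref{dec} follows from (Sect) and (FGL) on the $X$-cycle $\bP(L_1\oplus L_2\oplus\cO)$. Hence it holds for $Z$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main}, part 3]
An oriented cohomology theory satisfies (Dim), (Sect) and (FGL) \cite[Sections 4.1 and 5.2]{LM}. So there is a map $\vartheta:\Omega^*\to A^*$ sending $[f:Z\to X;L_1,\dots,L_r]$ to $f_*(c_1(L_1)\cdots c_1(L_r))$. It commutes with projective pushforwards, smooth pullbacks and external products. It is the only candidate, because the classes $f_*(1)$ generate.

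Every morphism of smooth schemes is a closed immersion followed by a smooth projection, and products are obtained from external products by pullback to the diagonal. So it suffices to show that $\vartheta$ commutes with pullback along a closed immersion $X'\subset X$ of smooth connected schemes. By the transversality axiom for $A^*$, this holds on the classes $[Z;L_\bullet]$ for which $Z$ and the derived scheme $Z\times_XX'$ are both smooth.

We claim that such classes generate. Let $k$ be infinite, let $Z$ be any $X$-cycle, and suppose that $\mu(Z)$ and $\mu(Z\times_XX')$ are at most $s$, where $s\ge0$. Embed $Z$ in $P$ by Lemma \ref{embed}, and apply Theorem \ref{tthick} with $P_1=P$ and $P_0=P\times_XX'$. Then $[Z;L_\bullet]=[H_1;\cO(Z),\widetilde L_\bullet]$, and both $H_1$ and $H_0=H_1\times_XX'$ have $\mu\le s-1$. The claim follows by induction. For finite $k$ it follows by the transfer argument of part 1.
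\end{proof}

We close with two comments on the scope of these results.

\begin{rmk}
The smoothness of $X$ is used to start the construction from a smooth ambient space, and it cannot simply be dropped. If $X$ is the spectrum of a nontrivial finite purely inseparable extension of $k$, no nonempty smooth $k$-scheme maps to $X$. Then $\Omega_*(X)=0$, whereas the class of $X$ in $d\Omega_*(X)$ has degree one. We prove nothing about singular $X$ over a perfect field.
\end{rmk}

\begin{rmk}
Main Theorem \ref{main} carries Annala's results \cite{A2}, such as the projective bundle formula, over to $\Omega^*$ over every field. The one axiom of an oriented cohomology theory that does not come with it is extended homotopy invariance. Over perfect fields this axiom is supplied by Corollary \ref{mgl}, and so depends on \cite{B}.
\end{rmk}

\end{document}
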